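# Linked fixed sets, Nielsen realization, and circle actions on aspherical manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension $n\ge5$ we construct a closed aspherical manifold whose fundamental group has infinite cyclic centre, but none of whose finite covers admits a circle action. We also show that generalized Nielsen realization fails for every nontrivial finite group in every dimension $n\ge4$. When $4\mid n$, the fundamental group can be taken word hyperbolic.

## 1. Introduction

Group actions are only assumed to be continuous.

### Circle actions

If the circle acts nontrivially on a closed aspherical manifold, the fundamental group has nontrivial centre. Conner and Raymond [CR] asked whether the converse holds. It holds in dimension 3, by work of Casson–Jungreis and Gabai.

Cappell, Weinberger and Yan [CWY] gave counterexamples, all of dimension at least 6, and predicted that there are examples in dimension 5. Each of their manifolds has a double cover homotopy equivalent to a product with a circle. This leaves the virtual form of the question. Hebestreit, Land, Lück and Randal-Williams [HLLR, §7.3] ask whether every central element is realized by a principal circle action on a finite cover.

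**Theorem A.** *For every $n\ge5$ there is a closed, orientable, smooth, aspherical $n$-manifold $M$ such that $\pi_1M$ has centre $\mathbb Z$, and no closed manifold homotopy equivalent to a finite cover of $M$ admits a nontrivial circle action.*

This settles the Conner–Raymond question in dimension 5, and its virtual form in all dimensions $n\ge5$.

### Nielsen realization

Let $X$ be a closed aspherical manifold whose fundamental group $\pi$ has trivial centre. The generalized Nielsen problem asks whether every finite subgroup $G\le\operatorname{Out}(\pi)$ is induced by an action on $X$.

Block and Weinberger [BW] gave high-dimensional counterexamples, using elements of order two and UNil groups. See [We] for a survey. In the other direction, Davis–Lück [DL] and Hilman–Kirstein–Kremer [HKK] proved realization for orientable $X$ of dimension at least 5 when $\pi$ is hyperbolic, $G$ has odd prime order, and the associated extension is pseudofree. Further positive cases are in [N].

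Realization for groups of odd order is [HKK, Question 1.1]. Realization for hyperbolic $\pi$ was conjectured by Lück [Lu, Conjecture 1.22], and [DL] records that no hyperbolic counterexample was known. Both fail.

**Theorem B.** *Let $G$ be a nontrivial finite group and let $n\ge4$. There are a closed orientable aspherical $n$-manifold $X$ with fundamental group $\pi$, and an extension $1\to\pi\to\Gamma\to G\to1$, with the following properties.*

1. *The group $\pi$ has trivial centre, and $G\to\operatorname{Out}(\pi)$ is injective.*
2. *If $X'$ is a closed manifold homotopy equivalent to $X$, then the action of $\pi$ on $\widetilde{X'}$ does not extend to $\Gamma$. Hence no action of $G$ on $X'$ induces $G\to\operatorname{Out}(\pi)$.*
3. *If $4\mid n$, then $\pi$ is word hyperbolic.*

We do not decide the Conner–Raymond question in dimension 4. Nor do we claim that the manifolds in B(3) have negatively curved Riemannian metrics.

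### Method

Conway [Co] showed that an aspherical homotopy ribbon disc exterior, with a suitable 2-dimensional fundamental group, is determined up to s-cobordism by its boundary and the epimorphism from the boundary group. The group need not be good in Freedman's sense.

We apply this idea to symmetries. A periodic map of the boundary that preserves the kernel of the epimorphism extends over the filling up to s-cobordism. Nothing forces it to extend periodically.

We construct a 4-manifold, homotopy equivalent to a graph, with such a boundary symmetry whose two fixed circles are *linked*. Smith theory shows that this is incompatible with a periodic extension. Conway's argument nevertheless provides a 5-dimensional substitute for the mapping torus. The group involved in Theorem A is free of rank two, so it matters that goodness is not required.

The other borrowed ideas are as follows. The use of Smith theory goes back to Borel and Conner–Raymond, and the passage to a mapping torus is from [CWY]. We close up our manifolds by Davis's reflection trick and by Charney–Davis hyperbolization. Feeding a non-residually finite group into the reflection trick is an idea of Mess.

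## 2. The obstruction

In this section $M$ is a closed, connected, oriented, aspherical manifold with fundamental group $\pi$, and $p$ is a prime. A class in $H_*(M;\mathbb Z)$ is *carried* by a subgroup $H\le\pi$ if it comes from $H_*(\widetilde M/H;\mathbb Z)$.

**Lemma 2.1.** *Let $h$ be a homeomorphism of $\widetilde M$ with $h^p=\mathrm{id}$. Let $H\le\pi$ commute with $h$, and let $a$ be carried by $H$. If an open set $U\subset M$ contains the image of $\operatorname{Fix}(h)$, then for every $k$ the reduction of $a$ modulo $p^k$ comes from $H_*(U;\mathbb Z/p^k)$.*

*Proof.* Put $R=\mathbb Z/p^k$. The space $\widetilde M$ is contractible and finite-dimensional. By Smith's theorem [Br, III.7.11], $\operatorname{Fix}(h)$ has the mod $p$ Čech cohomology of a point. By induction on $k$, the same holds with coefficients in $R$.

The group $H$ preserves $\operatorname{Fix}(h)$. Comparing the Cartan–Leray spectral sequences of the two $H$-coverings shows that
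$$\check H^*(\widetilde M/H;R)\to\check H^*(\operatorname{Fix}(h)/H;R)$$
is an isomorphism.

A class in $H^*(M,U;R)$ pulls back to zero on $\operatorname{Fix}(h)/H$, and hence on $\widetilde M/H$. It therefore evaluates to zero on $a$. Since $R$ is self-injective, $H^j(M,U;R)=\operatorname{Hom}_R(H_j(M,U;R),R)$, and these homomorphisms detect all nonzero elements. So $a$ maps to zero in $H_*(M,U;R)$. ∎

**Proposition 2.2.** *Let $h_1,h_2$ be lifts to $\widetilde M$ of one homeomorphism of $M$. Suppose that $h_i^p=\mathrm{id}$, and that $h_1,h_2$ are not conjugate by an element of $\pi$. Let $a_1,a_2$ be classes of complementary degrees, with $a_i$ carried by a subgroup commuting with $h_i$. Then the intersection number $a_1\cdot a_2$ is zero.*

*Proof.* Let $h$ be the homeomorphism of $M$. The images of the fixed sets of the lifts of $h$ cover the compact set $\operatorname{Fix}(h)$. Each image is open in $\operatorname{Fix}(h)$, by continuity and the discreteness of the fibres of $\widetilde M\to M$.

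Two lifts that agree at a point are equal. So two of these images coincide if the lifts are $\pi$-conjugate, and are disjoint otherwise. Consequently the images of $\operatorname{Fix}(h_1)$ and $\operatorname{Fix}(h_2)$ are disjoint compact sets.

Apply Lemma 2.1 to disjoint neighbourhoods of these sets. It gives $a_1\cdot a_2\equiv0\pmod{p^k}$ for every $k$. ∎

The next lemma is classical [CR].

**Lemma 2.3.** *Suppose that the centre of $\pi$ is infinite cyclic, generated by $z$, and that $M$ has a nontrivial circle action. Then there is a flow $\varphi_t$ on $\widetilde M$, commuting with $\pi$, such that $\varphi_1=z$.*

*Proof.* A periodic homeomorphism of $\widetilde M$ commuting with $\pi$ is the identity. Otherwise some power has prime order $p$, and the image of its fixed set misses a point $x\in M$. Lemma 2.1, with $H=\pi$, would then show that the mod $p$ fundamental class comes from $M\setminus\{x\}$.

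Lift the circle action to a flow $\psi_t$. It commutes with $\pi$, so $\psi_1=z^m$ for some $m$. If $m=0$, then $\psi_t$ is periodic for all rational $t$, so the action is trivial. Thus $m\neq0$. The map $z^{-1}\psi_{1/m}$ is periodic, so it is the identity. Set $\varphi_t=\psi_{t/m}$. ∎

## 3. A manifold whose boundary has linked fixed spheres

Fix a prime $p$ and an integer $k\ge1$, and put $d=2k-1$. The case $k>1$ is needed only for B(3).

Let $g$ act on $S^{2d+1}\subset\mathbb C^k\oplus\mathbb C^k$ by $g(x,y)=(e^{2\pi i/p}x,y)$. Its fixed set is a $d$-sphere $C$.

**Lemma 3.1.** *There is a smooth link of oriented $d$-spheres $L_0,\dots,L_{p-1}$ in $S^{2d+1}\setminus C$ such that:*

- *$gL_i=L_{i+1}$, with indices modulo $p$;*
- *the pairwise linking numbers vanish, and every proper sublink is trivial in $S^{2d+1}$;*
- *$\operatorname{lk}(L_i,C)=\ell\neq0$.*

For $k=1$ and $p=3$, the Borromean rings with their threefold symmetry are an example.

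*Proof.* **Case $k=1$, $p=2$.** Take the closure of the 4-strand braid $(\sigma_1\sigma_2\sigma_3^{-1})^2$, with braid axis $C$. The rotation exchanges its two components. Each is a closed 2-braid with one crossing, so it is unknotted and $\ell=2$. The components cross each other twice positively and twice negatively.

**Case $k=1$, $p$ odd.** Let $\beta$ be a $p$-strand braid whose permutation $\tau$ is a $p$-cycle. Call a set $I$ of strands *good* if the pure braid $\beta^p$ becomes trivial on forgetting the strands outside $I$. Goodness is invariant under $\tau$.

Suppose that some proper set of strands is bad, and let $I$ be one of least size. Choose a disc containing exactly the base points in $I$. Let $\gamma$ be a pure braid supported in this disc, with $\gamma|_I=(\beta^p|_I)^{-1}$. By minimality of $I$, forgetting any one strand of $I$ makes $\gamma$ trivial. Now
$$(\gamma\beta)^p=\gamma\,(\beta\gamma\beta^{-1})\cdots(\beta^{p-1}\gamma\beta^{1-p})\,\beta^p .$$
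Each conjugate of $\gamma$ here restricts trivially to every set not containing the corresponding $\tau$-translate of $I$. These $p$ translates are distinct, because $p$ is prime.

Replacing $\beta$ by $\gamma\beta$ therefore makes $I$ and its translates good. It changes the status of no other set of size at most $|I|$. After finitely many such steps, all proper sets are good. The closure of $\beta^p$ is then the required link, with $\ell=1$.

**Case $k>1$.** The spheres $\{y=tx\}$, for $t\in\mathbb C^*$, are disjoint. They link one another, and $C$, once. Tube together the spheres $t=1$ and $t=2$ along a generic arc to obtain $L_0$. Its translates are disjoint. We have $\ell=2$ and $\operatorname{lk}(L_0,g^jL_0)=4$ for $j\neq0$.

Tube $L_0$ to a small meridian of $g^jL_0$, and repeat the operation equivariantly. Linking numbers are symmetric since $d$ is odd. For odd $p$, the operation changes the numbers $\operatorname{lk}(L_0,g^{\pm j}L_0)$ by one, in either chosen direction, and changes no others. For $p=2$, it changes $\operatorname{lk}(L_0,gL_0)$ by two.

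So we can make all these linking numbers zero. A smooth link of $d$-spheres in $S^{2d+1}$ with $d>1$ and vanishing linking numbers is trivial [Ha]. ∎

**Proposition 3.2.** *Let $G$ be a finite group and let $g\in G$ have order $p$. There exist:*

- *a compact, connected, oriented, smooth $4k$-manifold $V$ with connected boundary $N$;*
- *a smooth orientation-preserving action of $G$ on $N$;*
- *a finite connected $G$-graph $P$, not a tree, whose edges are permuted freely;*
- *a homotopy equivalence $r:V\to P$.*

*They have the following properties.*

1. *The map $r|_N$ is equivariant, surjective, and surjective on $\pi_1$.*
2. *The fixed set of $g$ has two components $C_1,C_2\cong S^d$, with $GC_1\cap GC_2=\emptyset$, which $r$ sends to distinct vertices $v_1,v_2$.*
3. *The spheres $C_i$ bound singular discs $D_i$ in $V$ with $D_1\cdot D_2\neq0$.*

*If $G=\langle g\rangle$, then $P$ consists of $p$ edges joining $v_1$ to $v_2$, and $\operatorname{Fix}(g)=C_1\sqcup C_2$.*

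*Proof.* First let $G=\langle g\rangle$.

**The boundary.** Frame each $L_i$ by the framing that extends over a standard disc in $D^{2d+2}$. This framing is unique up to homotopy, since an embedded $S^{d+1}\subset S^{2d+2}$ has trivial normal bundle. So the framings can be chosen equivariantly.

Let $E$ be the link exterior. Its boundary components are copies of $S^d\times S^d$, with longitudes $\lambda_i$ and meridians $\mu_i$. Glue two copies $E_1,E_2$ of $E$, matching their $i$th boundary components by the map that exchanges the two factors. This map reverses orientation because $d$ is odd.

The result is an oriented $G$-manifold $N$. Its fixed set consists of the copies $C_1\subset E_1$ and $C_2\subset E_2$ of $C$.

**The filling.** For a proper subset $I\subset\mathbb Z/p$, let $V_I$ be the exterior in $D^{2d+2}$ of standard discs for the trivial link $\bigcup_{i\in I}L_i$. It is homotopy equivalent to a wedge of $d$-spheres, represented by the $\mu_i$ with $i\in I$. Its boundary is $E\cup\bigcup_iU_i$, where
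$$U_i=\begin{cases}D^{d+1}\times S^d,\text{ with core }\mu_i,& i\in I,\\ S^d\times D^{d+1},\text{ with core }\lambda_i,& i\notin I.\end{cases}$$

Put $V_1=V_{\{0\}}$ and $V_2=V_{\{1,\dots,p-1\}}$. The index sets are complementary, so exchanging factors identifies $U_i\subset\partial V_1$ with $U_i\subset\partial V_2$ for every $i$. Join $V_1$ to $V_2$ by the resulting $p$ cylinders $U_i\times[0,1]$. This defines $V$, and $\partial V=N$.

Let $r$ send $V_j$ to $v_j$ and project the $i$th cylinder onto the $i$th edge. Properties (1) and (2) are immediate.

**The homotopy type.** The inclusion $U_0\to V_1\simeq S^d$ is a homotopy equivalence. So the union of $V_1$, $V_2$ and the zeroth cylinder deformation retracts onto $V_2\simeq\bigvee_{i=1}^{p-1}S^d$.

For $i\neq0$, one end of the $i$th cylinder is attached along the $i$th sphere of this wedge. The other end is attached along $\lambda_i\subset V_1$, which is null-homotopic because $\operatorname{lk}(L_i,L_0)=0$.

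Thus $V$ is homotopy equivalent to a wedge of $p-1$ discs, each with its centre identified with a boundary point. This is equivalent to a wedge of $p-1$ circles. Now $r_*$ is a surjection between free groups of rank $p-1$, so it is an isomorphism. Hence $r$ is a homotopy equivalence.

**The intersection number.** Each $C_i$ maps to a point of $P$, so it bounds a singular disc $D_i$ in $V$.

In $E_1$, the sphere $C_1$ is homologous to $\ell\sum_i\mu_i$. The meridian $\mu_i$ of $E_1$ is the longitude $\lambda_i$ of $E_2$. This bounds a chain in $E_2$, since its linking number with every $L_j$ vanishes. That chain meets $C_2$ algebraically $\pm\ell$ times, and by equivariance the sign is independent of $i$.

So $C_1$ bounds a chain in $N$ that meets $C_2$ algebraically $\pm p\ell^2$ times. As $H_{d+1}(V)=0$, this chain is homologous to $D_1$ relative to $C_1$. Therefore
$$D_1\cdot D_2=\pm p\ell^2\neq0 .$$

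**General $G$.** Start with $G\times_{\langle g\rangle}N\to G\times_{\langle g\rangle}P$, and fill each copy of $N$ by a copy of $V$. Choose generators $x_1,\dots,x_m$ of $G$. Choose small balls $b_j,b_j'\subset\operatorname{int}E_1\setminus C_1$, all of whose translates are disjoint.

For each $y\in G$ and each $j$, attach an oriented 1-handle from $yb_j$ to $yx_jb_j'$. Map it to a new edge from $yv_1$ to $yx_jv_1$. The resulting manifold and graph are connected, and all the stated properties persist. ∎

**Notation.** Let $F=\pi_1V=\pi_1P$. Let $\Delta$ be the group of lifts of the $G$-action to the tree $\widetilde P$, so that $\Delta/F=G$. It acts smoothly, effectively, properly and cocompactly on
$$\widetilde N:=\partial\widetilde V=N\times_P\widetilde P .$$

Choose lifts $\tilde v_i$ of $v_i$, and let $g_i\in\Delta$ be the lift of $g$ that fixes $\tilde v_i$. It has order $p$ and fixes $\widetilde C_i=C_i\times\{\tilde v_i\}$ pointwise. Edge stabilizers in $\Delta$ are trivial, which gives two facts.

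**(3.3)** *The elements $g_1$ and $g_2$ are not conjugate by an element of $F$.* Otherwise $g_1$ would fix lifts of both $v_1$ and $v_2$, and hence an edge.

**(3.4)** *The group $\Delta$ has no nontrivial finite normal subgroup.* The fixed subtree of such a subgroup would be nonempty and $F$-invariant, so it would contain an edge.

## 4. Extending the symmetry up to s-cobordism

Here $k=1$, so $\dim V=4$. The following is Conway's argument [Co, §2], applied to $V$ in place of a disc exterior.

**Proposition 4.1.** *For every $y\in G$ there is a topological s-cobordism from $V$ to $V$ whose side boundary is the mapping cylinder of $y:N\to N$.*

*Proof.* Since $r|_N$ is equivariant, the homotopy equivalence $r^{-1}yr$ of $V$ restricts on $N$ to a map homotopic to $y$. Hence $y$ extends to a homotopy equivalence $f:V\to V$.

We have $H^2(V,N;\mathbb Z/2)\cong H_2(V;\mathbb Z/2)=0$. So the normal invariants of $V$ relative to $N$ form the group $H^4(V,N;\mathbb Z)\cong\mathbb Z$, and they are detected by the signature difference. Thus $f$ is normally cobordant to the identity relative to the boundary. Let $x\in L_5(\mathbb ZF)$ be the surgery obstruction of a normal cobordism.

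The surgery obstruction map
$$\mathcal N\big(V\times[0,1],\partial\big)\cong H_1(F;\mathbb Z)\longrightarrow L_5(\mathbb ZF)$$
is the assembly map, which is an isomorphism for free groups [Ca]. We can therefore stack on a normal self-cobordism of the identity with obstruction $-x$. Five-dimensional surgery then gives an h-cobordism. It is an s-cobordism because $\operatorname{Wh}(F)=0$. ∎

Now let $G=\langle g\rangle$. Glue together the ends of the s-cobordism for $g$. The result is a compact oriented 5-manifold $T$ containing $V$ as a two-sided hypersurface. It is aspherical, since its infinite cyclic cover is homotopy equivalent to $V$.

The boundary $\partial T$ is the mapping torus of $g:N\to N$. The suspension flow defines a smooth circle action on $\partial T$. This action is free except on the two tori $C_i\times S^1$, where the stabilizer is $\mathbb Z/p$.

The group $\pi_1\partial T$ surjects onto $\pi_1T$, and also onto the fundamental group of the mapping torus of $g:P\to P$. Both maps have kernel $\ker(\pi_1N\to F)$. Hence $T$ is homotopy equivalent to the latter mapping torus, and
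$$\pi_1T=\langle e_1,e_2\mid e_1^p=e_2^p\rangle .$$
Here $e_i$ is the class of an orbit in $C_i\times S^1$, and $z=e_1^p=e_2^p$ is the class of a free orbit.

In the s-cobordism, the two copies of $D_1$ and the annulus $C_1\times[0,1]$ form a singular 2-sphere. By asphericity it bounds a singular 3-ball, which we take to be a product near the two ends. After gluing we obtain a map $D^2\times S^1\to T$ with boundary $C_1\times S^1$, meeting $V$ exactly in $D_1$. Therefore
$$(D^2\times S^1)\cdot D_2=\pm D_1\cdot D_2\neq0. \tag{4.2}$$

## 5. Reflection

Let $Q$ be a compact, connected, oriented, aspherical $n$-manifold with nonempty boundary. Assume given:

- a group $\Theta$, containing $\pi_1Q$ as a normal subgroup of finite index, and an extension to $\Theta$ of the deck action on $\partial\widetilde Q$;
- a smooth manifold $B$ on which $\Theta$ acts smoothly, through an infinite quotient that acts properly and cocompactly;
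- an equivariant map $q:\partial\widetilde Q\to B$ which is a homeomorphism or a bundle with fibre $\mathbb R$.

The manifold $B$ has an invariant smooth triangulation [Il]. Let $\Sigma$ be an iterated barycentric subdivision of it, with vertex set $\mathcal S$. Then $\Sigma$ is a flag complex, and adjacent vertices lie in different $\Theta$-orbits. Call the elements of the finite set $S=\mathcal S/\Theta$ *colours*. The *mirror* of $s\in\mathcal S$ is the preimage under $q$ of the closed cell dual to $s$.

Let $W$ be the right-angled Coxeter group of $\Sigma$. Put
$$\mathcal U=(W\times\widetilde Q)/\!\sim,\qquad (w,x)\sim(ws,x)\ \text{ if $x$ lies in the mirror of $s$}.$$
A family of mirrors has a common point exactly when its vertices span a simplex, and the intersection is then contractible. Since $\widetilde Q$ is contractible and $\Sigma$ is flag, Davis's theorem says that $\mathcal U$ is a contractible manifold [Da1, §10; Da2, §11.1].

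Define $\chi:W\rtimes\Theta\to(\mathbb Z/2)^S$ by sending each generator of $W$ to its colour and sending $\Theta$ to zero. Put
$$\Gamma=\ker\chi,\qquad \Pi=\Gamma\cap(W\rtimes\pi_1Q).$$
Then $\Theta\le\Gamma$ and $\Gamma/\Pi\cong\Theta/\pi_1Q$. There is a retraction $\Gamma\to\Theta$ carrying $\Pi$ onto $\pi_1Q$.

The map $\chi$ is injective on the point stabilizers of $W\rtimes\pi_1Q$, so $\Pi$ acts freely on $\mathcal U$. The quotient
$$M(Q)=\mathcal U/\Pi=\big((\mathbb Z/2)^S\times Q\big)/\!\sim$$
is a closed orientable aspherical manifold with fundamental group $\Pi$. It is obtained from $Q$ by doubling successively along the mirrors of each colour.

**Lemma 5.1.** *If $n\ge5$ and $\operatorname{int}Q$ is smoothable, then $M(Q)$ is smoothable.*

*Proof.* The double of a manifold $Q'$ is $\partial(Q'\times[0,1])$. By collaring, its product with $\mathbb R$ is homeomorphic to an open subset of $\operatorname{int}Q'\times\mathbb R$.

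Apply this at each doubling, keeping as boundary only the interior of the region being doubled. We find that $M(Q)\times\mathbb R$ is homeomorphic to an open subset of $\operatorname{int}Q\times\mathbb R$, so it is smoothable. The product structure theorem [KS, Essay I] then smooths $M(Q)$. ∎

**Lemma 5.2.** *An element of $\Gamma$ that commutes with a finite-index subgroup $\Pi'\le\Pi$ lies in $\Theta$ and acts trivially on $B$.*

*Proof.* Write the element as $w\theta$. The group $K=\Pi'\cap\pi_1Q$ has finite index in $\Theta$, so all its orbits in $\mathcal S$ are infinite. Commutation with $K$ implies that $K$ fixes $w$. Thus $K$ preserves the finite set of generators occurring in a reduced word for $w$, and $w=1$.

Given $s\in\mathcal S$, choose distinct $s',s''\in Ks$ that are neither equal nor adjacent to $s$. Nontrivial powers of $ss'$ and $ss''$ lie in $\Pi'$. So $\theta$ preserves both $\{s,s'\}$ and $\{s,s''\}$, and it fixes $s$. ∎

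**Lemma 5.3.** *Let $A_1,A_2$ be compact connected oriented manifolds whose dimensions add up to $n$. Let $\alpha_i:(A_i,\partial A_i)\to(Q,\partial Q)$ be maps. Choose lifts $\tilde\alpha_i:\widetilde A_i\to\widetilde Q$, and let $K_i\le\pi_1Q$ be the corresponding images of $\pi_1A_i$. Put $B_i=q\tilde\alpha_i(\partial\widetilde A_i)$. Suppose that:*

- *$B_1$ and $B_2$ have disjoint images in $B/\Theta$;*
- *$\theta_i\in\Theta$ commutes with $K_i$ and fixes $B_i$ pointwise.*

*If $\Sigma$ is sufficiently fine, there are classes $a_i\in H_*(M(Q);\mathbb Z)$, carried by subgroups $H_i\le\Pi$ commuting with $\theta_i$, such that $a_1\cdot a_2=\alpha_1\cdot\alpha_2$.*

*Proof.* We may assume that $\alpha_i$ maps interior to interior. Let $J_i\subset\mathcal S$ consist of the vertices whose dual cells meet $B_i$, and let $S_i\subset S$ be the set of their colours. The images of the $B_i$ in $B/\Theta$ are compact. So we can take $\Sigma$ so fine that no mirror with colour in $S_1$ meets a mirror with colour in $S_2$. In particular $S_1\cap S_2=\emptyset$.

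For $s\in J_i$, the dual cells of $s$ and $\theta_is$ meet. These vertices have the same colour, so they are equal. Let $W_i\le W$ be generated by the $K_i$-invariant set $J_i$. Then $\theta_i$ commutes with
$$H_i=\Pi\cap(W_i\rtimes K_i).$$

The map $\tilde\alpha_i$ defines a relative cycle $c_i$ in $\widetilde Q/K_i$. Its boundary lies in the images of the mirrors of $J_i$. These images, and their finite unions and intersections, are locally polyhedral, so excision applies to them. After adding a chain in their union, we may therefore assume that each simplex of $\partial c_i$ lies in one of them.

The subspace $(W_i\cdot\widetilde Q)/H_i$ of $\mathcal U/H_i$ consists of copies of $\widetilde Q/K_i$ indexed by $w\in(\mathbb Z/2)^{S_i}$. They are glued in pairs along the mirrors of $J_i$. Hence
$$\sum_{w\in(\mathbb Z/2)^{S_i}}(-1)^{|w|}\,w\,c_i$$
is a cycle, where $|w|$ is the number of nonzero coordinates. Let $a_i$ be its class in $M(Q)$.

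By the choice of $\Sigma$, the two cycles do not meet on the boundary of any copy of $Q$. The only copy whose interior meets both cycles is the one indexed by $0$. There they agree with $\alpha_1$ and $\alpha_2$. ∎

## 6. Proof of Theorem A

Take $p=3$, and let $T$ be the manifold of §4. We first enlarge $T$ so that $e_1$ and $e_2$ die in every finite quotient.

**Step 1: the enlargement.** Higman's group
$$\mathrm{Hig}=\langle x_0,x_1,x_2,x_3\mid x_{i+1}^{-1}x_ix_{i+1}=x_i^2,\ i\in\mathbb Z/4\rangle$$
has no nontrivial finite quotient, and $x_0$ has infinite order [Hi]. Its presentation complex is aspherical [DV]. Let $Y$ be an oriented smooth 4-dimensional handlebody realizing this presentation. Choose a solid torus in $\partial Y$ whose core represents $x_0$.

Put $u_1=e_1e_2^{-1}$ and $u_2=e_1e_2^{-2}$. Both have infinite order in $\pi_1T/\langle z\rangle=\mathbb Z/3*\mathbb Z/3$, so $\langle u_j,z\rangle\cong\mathbb Z^2$.

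The non-free orbits have codimension two in $\partial T$. We can therefore represent $u_1,u_2$ by loops in the free part of $\partial T$ whose projections to the 3-dimensional orbit space are disjoint and embedded. The orbits through each loop have an invariant neighbourhood $(S^1\times D^2)\times S^1$ in the free part. Here the first circle represents $u_j$, and the action rotates the last circle.

Attach a copy of $Y\times S^1$ along each of these two neighbourhoods, using the chosen solid torus in $\partial Y$. Call the resulting oriented 5-manifold $Q_5$. It has the following properties.

- It is aspherical and $\pi_1T$ injects into $\pi_1Q_5$, since aspherical pieces have been glued along $\pi_1$-injective aspherical subspaces.
- The element $z$ is central. The boundary is connected and has a smooth circle action with finite stabilizers, whose free orbits represent $z$.
- In any finite quotient of $\pi_1Q_5$ we have $u_1=u_2=1$, and so $e_1=e_2=z=1$.
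- The elements $e_1,e_2$ are not conjugate. Indeed,
$$\pi_1Q_5/\langle z\rangle=\mathrm{Hig}*_{\mathbb Z}(\mathbb Z/3*\mathbb Z/3)*_{\mathbb Z}\mathrm{Hig}.$$
An element of order 3 fixes a unique vertex of the Bass–Serre tree. So an element conjugating the image of $e_1$ to that of $e_2$ would lie in $\mathbb Z/3*\mathbb Z/3$, where these images are not conjugate.
- Its interior is smoothable [KS], since $Q_5$ has the homotopy type of a 3-complex and $\mathrm{Top}/O$ is 2-connected.

**Step 2: closing up.** Put $Q=Q_5\times(S^1)^{n-5}$ and $\Theta=\pi_1Q$. The circle action on $\partial Q$ lifts to a flow on $\partial\widetilde Q$ whose time-one map is $z$. This flow is proper because $\langle z\rangle$ acts properly. It is therefore free, since $\mathbb R$ has no nontrivial compact subgroup.

Let $q:\partial\widetilde Q\to B$ be the quotient by the flow. The group $\Theta/\langle z\rangle$ acts properly and cocompactly on $B$. It acts effectively, because $\partial Q$ has free orbits.

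Let $M=M(Q)$, with fundamental group $\Pi$. It is smoothable by Lemma 5.1. The element $z$ acts trivially on $\mathcal S$, so it is central in $\Pi$. By Step 1, every finite-index subgroup of $\Pi$ contains $z$ and all conjugates of $e_1$ and $e_2$. By Lemma 5.2, the centre of every such subgroup is exactly $\langle z\rangle$. The retraction $\Pi\to\pi_1Q$ shows that $e_1$ and $e_2$ are not conjugate in $\Pi$.

Apply Lemma 5.3 to
$$A_1=(D^2\times S^1)\times(S^1)^{n-5},\qquad A_2=D_2\times\{\mathrm{pt}\},\qquad\theta_i=e_i,$$
using the maps in (4.2). For suitable lifts, $K_1=\langle e_1\rangle\times\mathbb Z^{n-5}$ and $K_2=1$, and $e_i$ acts on $\tilde\alpha_i(\partial\widetilde A_i)$ as the time-$\frac13$ map of the flow. So $e_i$ fixes $B_i$ pointwise. The images of $B_1$ and $B_2$ in $B/\Theta=\partial Q/S^1$ are disjoint.

We obtain classes $a_i$, carried by subgroups $H_i$ commuting with $e_i$, with $a_1\cdot a_2\neq0$.

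**Step 3: finite covers.** Let $M'$ be a closed manifold homotopy equivalent to the cover of $M$ with finite-index group $\Pi'$. Homotopy equivalences preserve intersection numbers up to sign. So the transfers of $a_1,a_2$ to $M'$ have intersection number $\pm[\Pi:\Pi']\,a_1\cdot a_2\neq0$.

By the double coset formula, the transfer of $a_i$ is a sum of classes carried by subgroups $\Pi'\cap\gamma H_i\gamma^{-1}$, with $\gamma\in\Pi$. Some pair of summands $a_1',a_2'$ therefore satisfies $a_1'\cdot a_2'\neq0$. The subgroup carrying $a_i'$ commutes with a $\Pi$-conjugate $e_i'\in\Pi'$ of $e_i$.

Suppose that $M'$ has a nontrivial circle action. Lemma 2.3 gives a flow $\varphi$ on $\widetilde{M'}$, commuting with $\Pi'$, with $\varphi_1=z$. Set
$$h_i=e_i'\circ\varphi_{-1/3}.$$
These are lifts of the same homeomorphism of $M'$, and $h_i^3=zz^{-1}=\mathrm{id}$. They are not $\Pi'$-conjugate, since $e_1'$ and $e_2'$ are not. The subgroup carrying $a_i'$ commutes with $h_i$. Proposition 2.2 gives $a_1'\cdot a_2'=0$, a contradiction. ∎

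## 7. Proof of Theorem B

Choose $g\in G$ of prime order $p$. It suffices to construct $X$ and $\Gamma$, with $\pi$ hyperbolic when $4\mid n$, such that:

**(a)** the centralizer of $\pi$ in $\Gamma$ is trivial;

**(b)** $g$ has two lifts $g_1,g_2\in\Gamma$ of order $p$ that are not $\pi$-conjugate;

**(c)** there are classes $a_i\in H_*(X;\mathbb Z)$, carried by subgroups commuting with $g_i$, with $a_1\cdot a_2\neq0$.

Indeed, (a) gives B(1). By Proposition 2.2, (b) and (c) exclude an action of $\Gamma$ on $\widetilde{X'}$ extending that of $\pi$. An extension with centreless kernel is determined by its outer action. So a realization of $G$ on $X'$ would lift to such an action of $\Gamma$. This gives B(2).

### 7.1. Arbitrary dimension

Take the 4-manifold $V$ of Proposition 3.2. Apply §5 with
$$Q=V\times(S^1)^{n-4},\qquad\Theta=\Delta\times\mathbb Z^{n-4},\qquad B=\partial\widetilde Q .$$
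Put $X=M(Q)$ and $\pi=\Pi$, so that $\Gamma/\pi=G$.

Property (a) follows from Lemma 5.2. Property (b) follows from (3.3) and the retraction $\Gamma\to\Theta$. Property (c) follows from Lemma 5.3 with $A_1=D_1\times(S^1)^{n-4}$, $A_2=D_2\times\{\mathrm{pt}\}$ and $\theta_i=g_i$.

### 7.2. Hyperbolic examples

Let $n=4k$, and take the $n$-manifold $V$ of Proposition 3.2. Lift to $\widetilde N$ the second barycentric subdivision of an invariant smooth triangulation of $N$. Call the result $\Sigma$.

Each vertex of $\Sigma$ has a *type* in $\{0,\dots,n-1\}$, namely the dimension of the simplex of which it is the barycentre. It also has a *colour*, namely its $\Delta$-orbit. Let $S$ be the set of colours. The spheres $\widetilde C_i$ are subcomplexes with vertices of types $0,\dots,d$. Their sets of colours $S_1,S_2$ are disjoint.

**A cube complex.** Let $Z$ have vertex set $(\mathbb Z/2)^S$. For each simplex $\sigma$ of $\Sigma$, and each coset of the subgroup generated by the colours of $\sigma$, include one cube of dimension $\dim\sigma+1$ with that coset as its vertex set. Its faces are the cubes given by the faces of $\sigma$ and the smaller cosets.

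Every vertex link of $Z$ is $\Sigma$. The group $\Delta$ acts on $Z$ through its action on $\Sigma$, fixing every vertex. Adding the coordinates of each type modulo 2 defines a $\Delta$-invariant folding $Z\to[0,1]^n$, which is a homeomorphism on each $n$-cube.

**Hyperbolization.** By [CD, Corollary 6.2], there is a compact connected orientable hyperbolic $n$-manifold with corners $R$ whose faces are indexed by those of $[0,1]^n$. The faces are totally geodesic and meet orthogonally, and each 0-dimensional face is a single point.

Replace each $n$-cube of $Z$ by a copy of $R$, gluing corresponding faces as prescribed by the folding. The result is a connected piecewise hyperbolic complex $Z^h$ with finitely many shapes of cells, and $\Delta$ acts on it. Call the points coming from vertices of $Z$, and their lifts to covers, *cone points*.

The link of a cone point is $\Sigma$ with its all-right spherical metric. Every other link is the join of a round sphere with the link of a simplex of $\Sigma$. Since $\Sigma$ is flag, all links are $\mathrm{CAT}(1)$. Hence the universal cover $\widehat Z$ of $Z^h$ is $\mathrm{CAT}(-1)$ [BH, II.4–5].

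**The manifold.** Replace a small cone neighbourhood of each cone point of $Z^h$ by a copy of $\widetilde V$. This gives a manifold $\overline X$ on which $F$ acts freely, properly and cocompactly. Put $X=\overline X/F$.

The manifold $X$ is orientable. Indeed, $Z/F$ is an oriented pseudomanifold, and we orient each copy of $R$ according to the degree of the folding on its cube. Since $N$ is connected, this orientation extends over each copy of $V$.

Both $\widetilde V$ and the cone on $\widetilde N$ are contractible. So there is an $F$-equivariant map $\overline X\to Z^h$ that is a homotopy equivalence, and $X$ is aspherical. Using the fixed cone point $0$ as base point, we have
$$\pi=\pi_1X=\pi_1(Z^h,0)\rtimes F .$$
Define $\Gamma=\pi_1(Z^h,0)\rtimes\Delta$. It acts on $\widehat Z$, and $\Gamma/\pi=G$. The subgroup $\pi$ acts freely away from the cone points, and its stabilizers at cone points are isomorphic to $F$.

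**Property (a).** Each cone point of $\widehat Z$ is the unique fixed point of its stabilizer in $\pi$. So the centralizer of $\pi$ fixes all cone points, and the geodesics between them. It is therefore a normal subgroup of $\Delta$ that meets $F$ trivially. By (3.4), it is trivial.

**Property (b).** This follows from (3.3) and the projection $\Gamma\to\Delta$.

**Property (c).** Consider the cubes of $Z$ given by simplices of $\widetilde C_i$ and cosets contained in $(\mathbb Z/2)^{S_i}$. They form a closed orientable $(d+1)$-manifold, which folds onto one face of $[0,1]^n$.

The faces of $R$ are orientable. So the corresponding subspace of $Z^h$ is again a closed orientable manifold. Let $Y_i$ be its component containing $0$. It is fixed pointwise by $g_i$, so $g_i$ commutes with the image $H_i$ of $\pi_1(Y_i,0)$ in $\pi_1(Z^h,0)\le\pi$.

At each cone point of $Y_i$, replace the cone on $\widetilde C_i$ by a lift of $D_i$. This defines a map $Y_i\to\overline X\to X$, whose homology class $a_i$ is carried by $H_i$. Since $S_1\cap S_2=\emptyset$, the images of these two maps meet only in the copy of $V$ at the vertex $0$. Hence $a_1\cdot a_2=\pm D_1\cdot D_2\neq0$.

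**Hyperbolicity.** We follow Belegradek [Be]. Triangulate $R$ geodesically, and consider the resulting 1-skeleton of $\widehat Z$. It is quasi-isometric to $\widehat Z$ [BH, I.7.45], so it is a hyperbolic graph. The group $\pi$ acts on it with finite edge stabilizers and finitely many orbits of edges.

We check that the graph is *fine*, meaning that each edge lies in finitely many embedded circuits of each length. There is an $\varepsilon>0$ such that any edge path avoiding a vertex $v$ avoids the $\varepsilon$-ball about $v$. Nearest-point projection onto this ball is 1-Lipschitz. So the two edges at $v$ of an embedded circuit of length $m$ are at distance bounded in terms of $m$ in the link of $v$.

All links are locally finite with finitely many shapes of cells. Each edge of the circuit thus leaves only finitely many choices for the next one. This proves fineness.

By Bowditch's definition [Bo], $\pi$ is hyperbolic relative to its infinite vertex stabilizers. These are finitely generated free groups. A group that is hyperbolic relative to hyperbolic subgroups is hyperbolic [Os, Corollary 2.41]. This proves B(3). ∎

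**Remark.** For $n\ge5$, every element of $G$ is induced by a homeomorphism of $X$, so only periodicity is obstructed. In §7.2 this follows from the Borel conjecture for hyperbolic groups [BL]. In §7.1, multiply the s-cobordism of Proposition 4.1 by $(S^1)^{n-4}$ and apply the s-cobordism theorem. This extends the boundary symmetry over $Q$, and hence over $X$. The same argument works for $n=4$ and $G=\mathbb Z/2$, since $F=\mathbb Z$ is then a good group [FQ].
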